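# Kendall's coupling conjecture is false in every dimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kendall proved that Brownian motion can be coupled co-adaptively together with all its stochastic areas, and conjectured the same for every finite family of iterated integrals. We disprove the conjecture and find the exact threshold in dimension $n\ge3$. The signature truncated at level $s$ has a successful co-adapted coupling if and only if $s\le2$. For $s\ge3$, two co-adapted copies started at distinct points almost surely never meet. The same failure occurs in the plane at all sufficiently high levels.

## 1. Introduction

Baudoin, Demni and Wang [BDW] study Brownian motion $w$ together with its quaternionic stochastic area $\mathfrak a=\operatorname{Im}\int dw\,\bar w$. They find its law by representing $\mathfrak a$ as a time-changed three-dimensional Brownian motion. Such pairs are the model hypoelliptic diffusions. A basic question is which methods extend from these models to general hypoelliptic diffusions, where there are no explicit formulas. This paper concerns the coupling method.

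Two Brownian motions $B,\tilde B$ in $\mathbb R^n$ are **co-adapted** if both are Brownian motions for one filtration. This includes Markovian couplings, and all couplings built by stochastic calculus from reflections, rotations and independent noise. A coupling is **successful** if the two processes meet almost surely.

Let $G_{n,s}$ be the free nilpotent group of rank $n$ and step $s$. Its Brownian motion is the truncated Stratonovich signature
$$g_t=g_0\otimes\Big(1,\int\circ dB,\ \iint\circ dB\otimes\circ dB,\ \dots\Big),$$
with terms up to level $s$. The process $(w,\mathfrak a)$ of [BDW] on $\mathbb H^n$ is a projection of Brownian motion on $G_{4n,2}$.

### Previous results

* Ben Arous, Cranston and Kendall [BCK] constructed a successful co-adapted coupling on $G_{2,2}$. Kendall and Price [KP] treated iterated time integrals of a scalar Brownian motion. Bénéfice [B1] treated $SU(2)$.
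* Kendall [K] constructed a successful co-adapted coupling on $G_{n,2}$ for every $n$. He **conjectured** that one exists for any finite set of iterated path and time integrals, given algebraically compatible initial conditions.
* Banerjee and Kendall [BK] state a positive result for polynomial line integrals in the plane, discussed below. They single out the groups $G_{n,s}$ as the next step.
* The negative results I know of concern only the speed of co-adapted couplings [BGM], or their ability to keep the two copies close [BJ].

Successful couplings that are not co-adapted exist on every $G_{n,s}$, by the parabolic Harnack inequality [VSC] and maximal coupling. Explicit ones in step two appear in [BGM, B2, LN].

### New results

**Theorem 1.** *There is an integer $s_0$ with the following property. Suppose that $n\ge3$ and $s\ge3$, or that $n=2$ and $s\ge s_0$. Then any two co-adapted Brownian motions on $G_{n,s}$ with $g_0\ne\tilde g_0$ satisfy*
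$$\mathbb P(g_t=\tilde g_t\text{ for some }t\ge0)=0.$$
*Together with [K], this shows that for $n\ge3$ a successful co-adapted coupling exists if and only if $s\le2$.*

For $n=1$ the group is $\mathbb R$ and reflection succeeds. Lattices are countable, so the conclusion of Theorem 1 passes to the compact quotients $\Gamma\backslash G_{n,s}$, even though Brownian motion is uniformly ergodic there.

Theorem 1 follows from two concrete statements. For $a,b\in\mathbb R^3$ define the traceless symmetric matrix
$$T(a,b)=\tfrac1{\sqrt2}\big(ab^{\mathsf T}+ba^{\mathsf T}-\tfrac23(a\cdot b)I\big).$$
For a Brownian motion $B$ in $\mathbb R^3=\operatorname{Im}\mathbb H$, let
$$d\mathfrak a=B\times\circ dB,\qquad d\mathfrak q=T(B,\circ d\mathfrak a).$$
Thus $\mathfrak a$ is the quaternionic area of $B$, and $\mathfrak q$ is its quadrupole moment.

**Theorem 2.** *Two co-adapted copies of the eleven-dimensional diffusion $(B,\mathfrak a,\mathfrak q)$ started at distinct points almost surely never meet. More precisely, let $N_t$ be the gauge (3.4), which vanishes exactly when the copies coincide. There is an absolute constant $\alpha>0$ such that $N_t^{-\alpha}$ is a supermartingale under every co-adapted coupling. Hence, for $0<r<1$,*
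$$\mathbb P\big(\inf_{t\ge0}N_t\le rN_0\big)\le r^\alpha .$$

**Theorem 3.** *There is an integer $m$ such that, for complex Brownian motion $B$, two co-adapted copies of*
$$\Big(B,\ \int B\circ d\bar B,\ \dots,\ \int B^m\circ d\bar B\Big)$$
*started at distinct points almost surely never meet.*

I do not determine the least possible $m$ or $s_0$.

**A conflict with the literature.** Theorem 3 contradicts [BK, Theorem 3]. That theorem asserts a successful Markovian coupling for planar Brownian motion with any finite family of polynomial line integrals satisfying Hörmander's condition. I have not traced the discrepancy to a particular step of [BK]. The proof below is self-contained and concerns only large families of integrals. Theorem 2, and the case $n\ge3$ of Theorem 1, are independent of it.

**Method.** Invariant differences of areas and the reduction to orthogonal correlation matrices come from [BCK, K]. Kendall also used a logarithmic submartingale to show that reflection and synchronous coupling alone cannot couple all areas when $n\ge3$. He overcame this with rotations, which give the area difference a drift. We construct functions that are submartingales for every choice of correlations.

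## 2. Reduction, and the mechanism in a simple case

The *drift* of an Itô process is the density of its finite variation part. Its *variance rate* is the density of its quadratic variation.

**Proof of Theorem 1 from Theorems 2 and 3.** Let $B_t$ be the first level of $g_t$. By the shuffle relations, the process of Theorem 2, formed from any three coordinates of $B$, is a function of the first three levels of $g_t$. The process of Theorem 3 is a function of the first $s_0=m+1$ levels.

Suppose $g_t=\tilde g_t$. If $B=\tilde B$ throughout $[0,t]$, their iterated integrals over that interval agree, and so $g_0=\tilde g_0$. Hence $B_r\ne\tilde B_r$ at some rational time $r<t$. Apply Theorem 3 from time $r$ if $n=2$. If $n\ge3$, apply Theorem 2 to three coordinates that include one in which $B_r$ and $\tilde B_r$ differ. The meeting event is thus contained in a countable union of null events. ∎

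**A simple case.** If time integrals are allowed, there is a short counterexample for $n\ge5$. It is not needed later. Let $Y$ and $Q$ be the differences between the two copies of $\int B\,dt$ and of $\int BB^{\mathsf T}dt$. Then $W=Q-BY^{\mathsf T}-Y\tilde B^{\mathsf T}$ satisfies
$$dW=-dB\,Y^{\mathsf T}-Y\,d\tilde B^{\mathsf T}.$$
Under any co-adapted coupling, its total variance rate is at least $(2n-2)|Y|^2$. Its variance rate in any one direction is at most $4|Y|^2$. So $\log|W|$ is a local submartingale, and $W$ cannot reach $0$ from $W_0\neq0$.

Without time integrals, drift terms appear, and the work is to control them.

## 3. Proof of Theorem 2

Matrices carry the Hilbert–Schmidt inner product. We identify a symmetric matrix $M$ with its quadratic form $M(h)=h^{\mathsf T}Mh$. We use the identities
$$\langle T(a,b),T(c,d)\rangle=(a\cdot c)(b\cdot d)+(a\cdot d)(b\cdot c)-\tfrac23(a\cdot b)(c\cdot d),$$
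$$T(a,b\times c)+T(b,c\times a)+T(c,a\times b)=0,\qquad \sum_iT(e_i,a\times e_i)=0 .$$
In particular $|T(a,b)|^2=|a|^2|b|^2+\frac13(a\cdot b)^2$.

### Step 1. The difference process

Put $C=\frac12(B+\tilde B)$ and $y=\frac12(\tilde B-B)$, and define
$$A=\tfrac14(\tilde{\mathfrak a}-\mathfrak a)-\tfrac12C\times y,\qquad
Z=\tfrac16(\tilde{\mathfrak q}-\mathfrak q)-\tfrac13T(C,C\times y)-T(C,A).$$
The two copies coincide exactly when $(y,A,Z)=0$. With Stratonovich differentials we have $dA=y\times dC$, and the cyclic identity gives
$$\begin{aligned}\tfrac12d(\tilde{\mathfrak q}-\mathfrak q)&=T(y,C\times dC)+T(C,y\times dC)+T(C,C\times dy)+T(y,y\times dy)\\&=d\,T(C,C\times y)+3T(C,dA)+T(y,y\times dy).\end{aligned}$$
Therefore
$$dA=y\times\circ dC,\qquad dZ=-T(A,\circ dC)+\tfrac13T(y,y\times\circ dy).\tag{3.1}$$

At a given time, let $(u,v)$ be an auxiliary centred Gaussian vector whose covariance is the density of the quadratic covariation of $(C,y)$. Write $\mathsf E$ for expectation over $(u,v)$, and set
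$$D=\mathsf E\,vv^{\mathsf T},\qquad k=\tfrac12\mathsf E(v\times u).$$
Both $u+v$ and $u-v$ have covariance $I$. Hence $\mathsf E\,uu^{\mathsf T}=I-D$, and $\mathsf E\,uv^{\mathsf T}$ is skew-symmetric. It follows that, for all vectors $p,q$,
$$\mathsf E[(p\cdot u)(q\cdot v)]=k\cdot(q\times p),\qquad \|D\|^2+2|k|^2\le\operatorname{tr}D.\tag{3.2}$$
The inequality is Bessel's inequality $\|\mathsf E(u+v)v^{\mathsf T}\|^2\le\mathsf E|v|^2$. We use nothing else about the coupling.

Let $\beta=\sqrt{2/3}$ and $V=(y,a,z)=(y,\beta A,\beta^2Z)$. Converting (3.1) to Itô form, we find that $V$ has noise $\xi$ and drift $\mathbf b$ given by
$$\xi=\Big(v,\ \beta\,y\times u,\ -\beta T(a,u)+\tfrac29T(y,y\times v)\Big),\qquad
\mathbf b=\Big(0,\ \beta k,\ \tfrac49\mathsf E\,T(v,y\times v)\Big).\tag{3.3}$$
Here we used $\mathsf E\,T(u,y\times u)=-\mathsf E\,T(v,y\times v)$.

### Step 2. The gauge

Following Hebisch and Sikora [HS], define $N(V)>0$ for $V\neq0$ by
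$$\frac{|y|^2}{N^2}+\frac{|a|^2}{N^4}+\frac{|z|^2}{N^6}=1,\tag{3.4}$$
and put $N(0)=0$. The function $F=\log N$ is smooth away from $0$. By (3.3), its drift and variance rate are homogeneous of degree $-2$ under $(y,a,z)\mapsto(ry,r^2a,r^3z)$. So we may compute at $N=1$. Write
$$X=|y|^2,\quad Y=|a|^2,\quad W=|z|^2,\qquad X+Y+W=1,$$
$$V^*=(y,2a,3z),\qquad m=|V^*|=\sqrt{X+4Y+9W},\qquad \lambda=\langle V,V^*\rangle\in[1,3].$$
Put $\eta=\langle V^*,\xi\rangle/m$. Differentiating (3.4) twice in the direction $\xi$ gives $\lambda F'=\langle V,\xi\rangle$ and
$$\lambda F''=|\xi|^2-4m\eta F'+2m^2F'^2\ge|\xi|^2-2\eta^2.$$
Thus
$$2\lambda\operatorname{drift}F\ \ge\ \mathcal E:=2\langle V,\mathbf b\rangle+\mathsf E|\xi|^2-2\mathsf E\eta^2.\tag{3.5}$$
We shall show that $\mathcal E\ge c(X+Y)$ for an absolute constant $c>0$.

### Step 3. Eliminating the coupling

Define vectors $b,\pi,\theta$ and quadratic forms $M,U$ by
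$$b=a\times y,\qquad \pi\cdot h=\langle z,T(a,h)\rangle,\qquad \theta\cdot h=\tfrac23\langle z,T(y,y\times h)\rangle,$$
$$M(h)=\langle z,T(h,y\times h)\rangle,\qquad U(h)=|y\times h|^2+|T(a,h)|^2.$$
Then $\eta=\beta\,p\cdot u+q\cdot v$, where
$$p=(2b-3\pi)/m,\qquad q=(y+\theta)/m.$$
Equations (3.2) and (3.3) give
$$\begin{aligned}
2\langle V,\mathbf b\rangle&=2\beta\,a\cdot k+\tfrac89\langle M,D\rangle,\\
\mathsf E|\xi|^2&\ge\operatorname{tr}D+\tfrac23\langle U,I-D\rangle-\tfrac49\beta\,k\cdot\big(3(a\cdot y)y-Xa\big),\\
\mathsf E\eta^2&\le\tfrac23|p|^2+D(q)+2\beta\,k\cdot(q\times p).
\end{aligned}$$
In the second line we dropped the square of $\frac29T(y,y\times v)$. In the third we dropped $-\frac23D(p)$. Set
$$\kappa=2+\tfrac49X,\qquad g_0=\kappa a-\tfrac43(a\cdot y)y,\qquad g=g_0-4q\times p,$$
$$S=\tfrac23U-\tfrac89M+2qq^{\mathsf T}.$$
Then
$$\mathcal E\ge\tfrac23(\operatorname{tr}U-2|p|^2)+\operatorname{tr}D-\langle S,D\rangle+\beta\,g\cdot k.$$
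Use the inequality in (3.2), and complete the squares in $D$ and $k$. This gives
$$6\mathcal E\ \ge\ \Delta:=4\operatorname{tr}U-8|p|^2-\tfrac32\|S\|^2-\tfrac12|g|^2.\tag{3.6}$$
The right side does not depend on the coupling.

### Step 4. Estimating the terms of $\Delta$

Since $b\perp a$, we have
$$|b|^2\le XY,\qquad|\pi|^2\le\tfrac43YW,\qquad|b\cdot\pi|\le Y\sqrt{XW}.\tag{3.7}$$
Using $12Y\sqrt{XW}\le4Y^2+9XW$, we obtain
$$m^2|p|^2\le4XY+12YW+4Y^2+9XW\le4Y+9W.$$
With $\rho=X/m^2$, this reads
$$|p|^2\le1-\rho.\tag{3.8}$$

**The matrix $S$.** We have $U=(X+Y)I-yy^{\mathsf T}+\frac13aa^{\mathsf T}$. Hence
$$\operatorname{tr}U=2X+\tfrac{10}3Y,\qquad\|U\|^2\le2X^2+\tfrac{14}3XY+\tfrac{34}9Y^2.$$
Choose an oriented orthonormal basis with $y=\sqrt X\,e_3$. In this basis,
$$M(h)=\sqrt{2X}\,\big[z_{12}(h_1^2-h_2^2)+(z_{22}-z_{11})h_1h_2+h_3(z_{23}h_1-z_{13}h_2)\big]$$
and $\theta=\frac23\sqrt2X(z_{23},-z_{13},0)$. With $W_1=2(z_{13}^2+z_{23}^2)\le W$, we read off
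$$\operatorname{tr}M=0,\quad My=\tfrac34\theta,\quad\theta\perp y,\quad|\theta|^2=\tfrac49X^2W_1,\quad\|M\|^2\le2XW-\tfrac32XW_1.$$
It follows that $\langle U,M\rangle=\frac13M(a)=-\frac13b\cdot\pi$. Also $\|M\|\le\frac12X+W$, so
$$m^2\Big(4U(q)-\tfrac{16}3M(q)\Big)\le\tfrac{16}3XY+|\theta|^2\Big(4X+\tfrac{16}3Y+\tfrac{16}3\|M\|-8\Big)\le\tfrac{16}3XY.$$
Insert these bounds into the expansion
$$\tfrac32\|S\|^2=\tfrac23\|U\|^2+\tfrac{32}{27}\|M\|^2-\tfrac{16}9\langle U,M\rangle+4U(q)-\tfrac{16}3M(q)+6|q|^4.$$
The result is
$$\begin{aligned}\tfrac32\|S\|^2\le{}&\tfrac43X^2+\tfrac{28}9XY+\tfrac{68}{27}Y^2+\tfrac{64}{27}XW-\tfrac{16}9XW_1\\&+\tfrac{16}{27}b\cdot\pi+\frac{16XY}{3m^2}+6|q|^4.\end{aligned}\tag{3.9}$$

**The vector $g$.** We have $|g_0|\le\kappa\sqrt Y$, $\ \frac12\kappa^2\le2+X$, and $g_0\times y=\kappa b$. Since $|p|\le1$,
$$\frac4m|p||g_0||\theta|\le\frac83\,\frac{\kappa\sqrt{XY}}m\sqrt{XW_1}\le\frac{\kappa^2XY}{m^2}+\tfrac{16}9XW_1.$$
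Now $\frac12|g|^2=\frac12|g_0|^2-4p\cdot(g_0\times q)+8|q\times p|^2$, so
$$\tfrac12|g|^2\le(2+X)Y-\frac{4\kappa}mp\cdot b+\frac{\kappa^2XY}{m^2}+\tfrac{16}9XW_1+8|p|^2|q|^2.\tag{3.10}$$
The terms $\pm\frac{16}9XW_1$ cancel when (3.9) and (3.10) are added.

**The terms in $b$ and $\pi$.** Let
$$\mu=96-12\kappa-\tfrac{16}{27}m^2=72-\tfrac{16}{27}(10X+4Y+9W)\in[0,70].$$
Use (3.7), together with $32-8\kappa+\kappa^2\le20$ and $70Y\sqrt{XW}\le32Y^2+39XW$. We get
$$\begin{aligned}
m^2\Big(8|p|^2-\frac{4\kappa}mp\cdot b+\tfrac{16}{27}b\cdot\pi\Big)+\kappa^2XY
&=(32-8\kappa)|b|^2+\kappa^2XY+72|\pi|^2-\mu\,b\cdot\pi\\
&\le20XY+96YW+32Y^2+39XW.
\end{aligned}\tag{3.11}$$

**The terms in $|q|$.** Write $|q|^2=\rho+\varepsilon$. Then $\varepsilon\le\frac49X^2W/m^2\le\frac4{81}(1-\rho)$. By (3.8) and $(\rho-X/2)^2\ge0$,
$$\begin{aligned}8|p|^2|q|^2+6|q|^4&\le(\rho+\varepsilon)(8-2\rho+6\varepsilon)\le8\rho-2\rho^2+12\varepsilon\\&\le\tfrac12X^2+\frac{8X-2X^2+\frac{16}3X^2W}{m^2}.\end{aligned}\tag{3.12}$$

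### Step 5. Positivity

Substitute (3.9)–(3.12) into (3.6), and homogenize using $X+Y+W=1$. We obtain $\Delta\ge P-R/m^2$, where
$$P=\tfrac{37}6X^2+\tfrac{137}9XY+\tfrac{238}{27}Y^2+\tfrac{152}{27}XW+\tfrac{34}3YW,$$
$$R=\big(6X^2+\tfrac{100}3XY+32Y^2+47XW+96YW\big)(X+Y+W)+\tfrac{16}3X^2W.$$
Multiplying out with $m^2=X+4Y+9W$ gives
$$\begin{aligned}m^2P-R={}&X^2\Big(\tfrac16X+\tfrac59Y+\tfrac{151}{54}W\Big)+\frac X{27}\big(118Y^2-148YW+99W^2\big)\\&+\frac Y{27}\big(88Y^2-90YW+162W^2\big).\end{aligned}$$
Both quadratic forms in $(Y,W)$ are at least $25(Y^2+W^2)$. Therefore
$$m^2\Delta\ge\tfrac16(X+Y)(X^2+Y^2+W^2)\ge\tfrac1{18}(X+Y).$$

By (3.5) and (3.6), the drift of $F$ is at least $c(X+Y)$, with $c>0$ absolute. On the other hand,
$$\lambda F'=(y+\tfrac13\theta)\cdot v+\beta(b-\pi)\cdot u.$$
So the variance rate of $F$ is at most $c'(X+Y)$, with $c'$ absolute.

For $\alpha=2c/c'$, Itô's formula shows that $N^{-\alpha}=e^{-\alpha F}$ is a nonnegative local supermartingale until $N$ reaches $0$. Optional stopping at the first time $N=rN_0$ shows that this time is finite with probability at most $r^\alpha$. Hence $N$ never reaches $0$, and $N^{-\alpha}$ is a supermartingale for all time. ∎

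## 4. Proof of Theorem 3

Notation in this section is independent of Section 3. The plane is critical, because the logarithm of the modulus of a conformal martingale has zero drift. We first construct quantities that are exactly conformal martingales under all rotation couplings. They control the process when high moments dominate. In the remaining states we show that a suitable gauge increases in expectation.

Let $x=\tilde B-B$. For complex polynomials $f$ of degree at most $m$, put
$$\nu_t(f)=\nu_0(f)+\int_0^tf(\tilde B)\circ d\bar{\tilde B}-\int_0^tf(B)\circ d\bar B .$$
The linear functional $\nu_0$ records the initial differences, with $\nu_0(1)=\bar x_0$. Set
$$M_k(t)=\nu_t\big((\,\cdot-B_t)^k\big).$$
Then $M_0=\bar x$, and the copies coincide exactly when $M_0=\dots=M_m=0$. For $k\ge1$,
$$dM_k=-kM_{k-1}\circ dB+x^k\circ d\bar{\tilde B}.\tag{4.1}$$
The set-up is invariant under translations, rotations and Brownian scaling. Under scaling, $M_k$ has degree $k+1$.

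### 4.1. Corrected moments

For $3\le k\le m$ define a polynomial in three complex variables by
$$f_k(\zeta;b,\tilde b)=(\zeta-b)^k-\tfrac k2(\tilde b-b)^{k-2}(\zeta-b)^2+\big(\tfrac k2-1\big)(\tilde b-b)^{k-1}(\zeta-b).$$
Put
$$W_k=\nu_t\big(f_k(\,\cdot\,;B_t,\tilde B_t)\big)=M_k-\tfrac k2x^{k-2}M_2+\big(\tfrac k2-1\big)x^{k-1}M_1.$$
Brackets below are complex bilinear. Thus $d\langle B,B\rangle=0$ and $d\langle B,\bar B\rangle=2\,dt$.

**Lemma 4.** *Under every co-adapted coupling,*
$$dW_k=\nu(\partial_bf_k)\,dB+\nu(\partial_{\tilde b}f_k)\,d\tilde B+\nu(\partial_b\partial_{\tilde b}f_k)\,d\langle B,\tilde B\rangle .$$

*Proof.* Write $f=f_k$ and $f'=\partial_\zeta f$. By construction, $f$ vanishes at $\zeta=b$ and at $\zeta=\tilde b$, and $f'$ takes the same value at these two points. For a fixed polynomial $h$,
$$d\nu(h)=h(\tilde B)\,d\bar{\tilde B}-h(B)\,d\bar B+\big(h'(\tilde B)-h'(B)\big)dt .$$
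So the term $(d\nu)(f)$ in the product rule vanishes. The covariation terms between $\nu$ and the coefficients of $f$ are
$$\partial_bf(\tilde B)\,d\langle B,\bar{\tilde B}\rangle-\partial_{\tilde b}f(B)\,d\langle\tilde B,\bar B\rangle+2\big(\partial_{\tilde b}f(\tilde B)-\partial_bf(B)\big)dt .$$
Differentiate the identities $f(b;b,\tilde b)=f(\tilde b;b,\tilde b)=0$. This shows that the first two coefficients vanish, and that the last equals $2(f'(B)-f'(\tilde B))=0$. The remaining terms are those in the statement. ∎

### 4.2. The gauge

Fix $\delta=10^{-4}$ and $\gamma=\delta/20$. We shall choose $\lambda$ large, and then $m$ large. Put
$$\Lambda_0=1,\qquad\Lambda_1=\lambda^9,\qquad\Lambda_2=\lambda^{12},\qquad\Lambda_3=\lambda^{13},$$
$$L_j=\Big(\frac{|M_j|}{\Lambda_j}\Big)^{1/(j+1)}\ \ (j=0,1,2),\qquad L=\max(L_0,L_1,L_2),$$
$$H=\max_{3\le k\le m}\Big(\frac{|W_k|}{\Lambda_3}\Big)^{1/(k+1)},\qquad N=\max(H,L).$$
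The copies coincide exactly when $N=0$. With $\psi(r)=e^{2(r^2-1)}$, define on $\{N>0\}$
$$F=\max\big\{\log H+\gamma\,\psi(|x|/N),\ \ \log L+2\gamma\big\}.$$
This function is continuous, and $\log N\le F\le\log N+2\gamma$. Call a state **low** if $F=\log L+2\gamma$.

**Lemma 5.** *If $\lambda$ is large enough, independently of $m$, then $F$ is a local submartingale as long as $N>0$ and the state is not low.*

*Proof.* In such a state $L<e^{-\gamma}H$, so $F=\log H+\gamma\psi(|x|/H)$. This expression is increasing in $H$ for $H\ge|x|$. Locally, $F$ is therefore a maximum of finitely many functions
$$F_k=\operatorname{Re}\ell_k+\gamma\psi(|xe^{-\ell_k}|),\qquad \ell_k=\frac{\log(W_k/\Lambda_3)}{k+1}.$$
By Tanaka's formula, it suffices to show that $F_k$ has nonnegative drift whenever $k$ attains the maximum in $H$.

Scale so that $H=1$. Then $|W_k|=\Lambda_3$, all $|W_j|\le\Lambda_3$, $\ |x|\le e^{-\gamma}$, and $|M_0|,|M_1|,|M_2|\le\Lambda_2$. From the definitions of $f_k$ and $W_{k-1}$, with $C$ absolute,
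$$|\nu(\partial_bf_k)|\le k\Lambda_3+Ck^3e^{-\gamma k}\Lambda_2,\qquad
|\nu(\partial_{\tilde b}f_k)|+|\nu(\partial_b\partial_{\tilde b}f_k)|\le Ck^3e^{-\gamma k}\Lambda_2.$$
(For $k=3$, use $|M_2|\le\Lambda_2$ in place of the bound on $W_{k-1}$.) Lemma 4 now gives
$$d\ell_k=p\,dB+p'\,d\tilde B+p''\,d\langle B,\tilde B\rangle,\qquad |p|\le1+\frac{C_\gamma}\lambda,\quad|p'|,|p''|\le\frac{C_\gamma}\lambda,\tag{4.2}$$
uniformly in $k$ and $m$.

The drift of $F_k$ is an affine function of the real $2\times2$ correlation matrix of $dB$ and $d\tilde B$. That matrix is a contraction, hence a convex combination of orthogonal matrices. So it is enough to check rotations and reflections.

*Rotations.* Here $d\tilde B=e^{i\phi}dB$ and $d\langle B,\tilde B\rangle=0$. Both $dx$ and $d\ell_k$ are complex multiples of $dB$. Since $F_k$ is plurisubharmonic in $(x,\ell_k)$, its drift is nonnegative.

*Reflections.* Here
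$$dB=-\omega\,d\xi+i\omega\,d\xi',\qquad d\tilde B=\omega\,d\xi+i\omega\,d\xi',$$
where $|\omega|=1$ and $\xi,\xi'$ are independent real Brownian motions. At the point considered we may take $x\in[0,1]$ and $\ell_k=0$.

Suppose first that $|p|\le1$ and $p'=p''=0$. Then $\ell_k$ has no drift. With $\varrho=xe^{-\ell_k}$ and $c=xp\omega$,
$$d\varrho=(2\omega+c)\,d\xi-ic\,d\xi'+2p\omega^2dt.$$
Put $c_1=\operatorname{Re}c$ and $w=\operatorname{Re}(2\omega+c)$, so that $|c_1|\le x\le1$. The drift of $|\varrho|^2$ is
$$4+2|c|^2+8c_1\operatorname{Re}\omega\ \ge\ 4-2c_1^2+4c_1w.$$
Its variance rate is at least $4x^2w^2\ge4c_1^2w^2$. Hence
$$\operatorname{drift}F_k\ge2\gamma\psi(x)\big[3-2c_1^2+(1+2c_1w)^2\big]\ge2\gamma e^{-2}.$$
The drift is a continuous function of $(x,\omega,p,p',p'')$ that does not involve $k$. By compactness it stays positive under (4.2) when $\lambda$ is large. ∎

### 4.3. Gain from a low state

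**Lemma 6.** *If $\lambda$ is large enough and then $m$ is large enough, there is $c_*>0$ with the following property. From every low state and under every co-adapted coupling, there is a bounded stopping time $\sigma$ such that*
$$|F_t-F_0|\le3\quad(t\le\sigma),\qquad \mathbb EF_\sigma\ge F_0+c_*.$$

*Proof.* Scale so that $L=1$ at time $0$. Then $F_0=2\gamma$ and $N_0<2$. Choose $j$ with $L_j=1$ at time $0$. Set $T_0=\delta^2$, $T_1=\lambda^8$, $T_2=\lambda^4$, and
$$\sigma=T_j\wedge\inf\{t:\ N_t=10\text{ or }L_j(t)=\tfrac12\}.$$
Up to time $\sigma$ we have $\frac12\le N\le10$, which gives the first assertion.

**Case $j=1$ or $2$.** Constants $C$ in this case are absolute. By (4.1) and $d\langle B,B\rangle=0$, for $i=1,2,3$ we have
$$dM_i=-i\,M_{i-1}\,dB+dE_i,$$
where $E_i$ is an Itô process with coefficients bounded by $C$ up to time $\sigma$. Also $|M_i|\le C\Lambda_i$ up to that time. Thus
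$$\mathbb E|M_j(\sigma)-M_j(0)|\le C\big(\Lambda_{j-1}\sqrt{T_j}+T_j\big)\le C\Lambda_j/\lambda,$$
and so $\mathbb P(L_j(\sigma)=\frac12)\le C/\lambda$.

Before time $\sigma$ we have $|M_j|\ge\Lambda_j/8$. The Itô isometry, applied to the equation for $M_{j+1}$, gives
$$\Lambda_j^2\,\mathbb E\sigma\le C(\Lambda_{j+1}^2+T_j^2).$$
Hence $\mathbb P(\sigma=T_j)\le C/\lambda^2$. So $N_\sigma=10$ with probability at least $1-C/\lambda$, and $\mathbb EF_\sigma\ge F_0+1$ for large $\lambda$.

Fix $\lambda$ so that this and Lemma 5 both hold.

**Case $j=0$.** Normalize so that $B_0=0$ and $\tilde B_0=1$. The idea is that high moments still detect the point $\tilde B_0$ after $\tilde B$ has moved towards $B$. This gains order $\delta$ in time $\delta^2$.

Let $f(\zeta)=((1+\zeta)/2)^m$ and $I=\int_0^{\delta^2}f(\tilde B)\circ d\bar{\tilde B}$. We claim that
$$\sup_{\zeta\in\mathbb C}\mathbb P\big(|I-\zeta|\le2m^{-4}\big)\to0\qquad(m\to\infty).\tag{4.3}$$
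To see this, let $\beta_r=m^2(\tilde B_{r/m^4}-1)$, a standard complex Brownian motion. We have $f(1+m^{-2}z)=1+z/(2m)+O(m^{-2})$, in $C^1$ on compact sets. Therefore
$$m^3\int_0^{m^{-4}}f(\tilde B)\circ d\bar{\tilde B}=m\bar\beta_1+\tfrac14|\beta_1|^2-i\mathcal A+o_{\mathbb P}(1),$$
where $\mathcal A=\frac12\operatorname{Im}\int_0^1\bar\beta\,d\beta$ is the Lévy area.

Condition on $(\beta_r)_{r\ge1}$. This fixes $\beta_1$ and the rest of the integral $I$. Lévy's formula [L] gives
$$\big|\mathbb E(e^{i\tau\mathcal A}\mid\beta_1)\big|\le\frac{\tau/2}{\sinh(\tau/2)}.$$
So the conditional density of $\mathcal A$ is bounded by an absolute constant. This proves (4.3).

The integral $\int f(B)\circ d\bar B$ over $[0,\delta^2]$, stopped when $|B|=\frac12$, has $L^1$ norm $O(m(3/4)^m)$. Consider the event $\mathcal G$ on which
$$\sup_{t\le\delta^2}\max(|B_t|,|\tilde B_t-1|)\le20\delta,\qquad \operatorname{Re}\tilde B_{\delta^2}\le1-\delta,\qquad|\nu_{\delta^2}(f)|\ge m^{-4}.$$
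The first condition fails with probability at most $0.01$, by Doob's inequality. The second holds with probability greater than $0.15$. By (4.3) and the $L^1$ bound, the probability that the first holds and the third fails tends to zero. Thus $\mathbb P(\mathcal G)\ge\frac1{10}$ for large $m$, uniformly in $\nu_0$ and in the coupling.

We next show that, for large $m$,
$$N_\sigma\ge|x_\sigma|+\delta/2\quad\text{on }\mathcal G.\tag{4.4}$$
On $\mathcal G$ we have $\frac12<|x|<2$ throughout $[0,\delta^2]$. If $\sigma<\delta^2$, then $N_\sigma=10$ and (4.4) is clear.

Otherwise, evaluate everything at time $\sigma=\delta^2$. The definitions give $|M_k|\le2m\Lambda_3N^{k+1}$ for all $k\le m$. Expanding $f$ about $B$, we get
$$m^{-4}\le|\nu(f)|=2^{-m}\Big|\sum_{k=0}^m\binom mk(1+B)^{m-k}M_k\Big|\le20m\Lambda_3\Big(\frac{|1+B|+N}2\Big)^m.$$
So $|1+B|+N\ge2-\delta/4$ for large $m$. The inequality $|1+z|\le1+\operatorname{Re}z+\frac12|z|^2$, applied to $z=B$ and $z=x-1$, gives
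$$|1+B|+|x|\le2+\operatorname{Re}(\tilde B-1)+1000\delta^2\le2-0.9\,\delta.$$
Subtracting proves (4.4).

We always have $F_\sigma\ge\log|x_\sigma|+2\gamma$. On $\mathcal G$, (4.4) improves this to
$$F_\sigma\ge\log N_\sigma\ge\log|x_\sigma|+\delta/5=\log|x_\sigma|+2\gamma+\delta/10 .$$
Since $|d\langle x,x\rangle|\le4\,dt$, the drift of $\log|x|$ is at least $-8$ while $|x|\ge\frac12$. Therefore
$$\mathbb EF_\sigma-F_0\ge\delta/100-8\delta^2>0.\qquad∎$$

### 4.4. Conclusion

Fix $R,R'$ with $-R<F_0<R'$. Alternate two kinds of phase:

1. From a state that is not low, run until the state is low or $F$ leaves $(-R,R')$.
2. From a low state, run for the stopping time of Lemma 6, applied conditionally on the past.

Stop when a phase ends with $F\notin(-R,R')$. Throughout this procedure $F$ lies in $[-R-3,R'+3]$. If a phase of the first kind lasts forever, then $F$ converges by Lemma 5, and we use its limit as the final value.

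By Lemmas 5 and 6, the values of $F$ at the ends of the phases form a bounded submartingale. Each phase of the second kind gains at least $c_*$ in conditional expectation. So there are almost surely only finitely many phases. The terminal time $\tau\le\infty$ satisfies $\mathbb EF_\tau\ge F_0$, and hence
$$\mathbb P(F_\tau\le-R)\le\frac{R'+3-F_0}{R'+3+R}.$$

Suppose the copies meet, and that $F<R'$ up to their first meeting time. As that time is approached, $F\to-\infty$. So the procedure stops earlier, with $F_\tau\le-R$. Letting $R\to\infty$ shows that this event has probability zero.

Finally, $N$ is continuous, so $F$ is bounded above before any finite meeting time. Letting $R'\to\infty$ completes the proof of Theorem 3, and with it the proof of Theorem 1. ∎
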